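\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\WR}{\mathcal{WR}}
\newcommand{\Lv}{\mathrm L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Mat}{\mathbb M}
\newcommand{\ot}{\,\overline\otimes\,}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{W$^*$-superrigidity of wreath-like products\\ over relatively hyperbolic groups}
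\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be a non-parabolic subgroup of a finitely generated relatively hyperbolic group, acting faithfully on a set with infinite orbits. We prove that every wreath-like product with property (T) associated with this action is W$^*$-superrigid. There is no assumption on the peripheral subgroups, on the stabilizers, or on the nontrivial base group. As an application, every countable group is the outer automorphism group of $2^{\aleph_0}$ W$^*$-superrigid groups with property (T).
\end{abstract}

\section{Introduction}

A countable group $G$ is \emph{W$^*$-superrigid} if every group $H$ with $\Lv(H)\cong\Lv(G)$ is isomorphic to $G$. The first such groups were found by Ioana, Popa and Vaes \cite{IPV}. Connes' rigidity conjecture \cite{Co82} predicted that all ICC groups with property (T) are W$^*$-superrigid. It was disproved in 2026 by Zhou \cite{Zh} and, independently, by OpenAI (see \cite[\S1.2]{OA}). One therefore wants to know what additional structure makes a property (T) group superrigid. Lattices over local fields of characteristic zero are treated in \cite{OA}. The first property (T) examples, due to Chifan, Ioana, Osin and Sun \cite{CIOS1}, have the following form.

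\begin{defn}[\cite{CIOS1}]
Let $A$, $B$ be groups and $B\curvearrowright I$ an action. We write $G\in\WR(A,B\curvearrowright I)$, and call $G$ a \emph{wreath-like product}, if there is an exact sequence
$$1\longrightarrow\bigoplus_{i\in I}A_i\longrightarrow G\stackrel{\pi}\longrightarrow B\longrightarrow1$$
with $A_i\cong A$ and $gA_ig^{-1}=A_{\pi(g)i}$ for all $g\in G$ and $i\in I$.
\end{defn}

By \cite[Theorem 1.3]{CIOS1}, such a group with property (T) is W$^*$-superrigid if $A$ is nontrivial abelian, $B$ is a nontrivial ICC subgroup of a hyperbolic group, and the stabilizers are amenable. Versions for twisted algebras, central extensions and direct products appear in \cite{CFOT,CD}; see also \cite{DV}. The sequel \cite[Theorem 2.9]{CIOS2} considers a larger class. There $A$ is abelian or ICC, the action is faithful with infinite orbits, and $B$ is a non-parabolic ICC subgroup of a relatively hyperbolic group with residually finite peripheral subgroups. That theorem only compares two groups of the class with each other, so it does not give superrigidity.

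Our main result contains both theorems.

\begin{thm}\label{main}
Let $A$ be a nontrivial group and let $B$ be a non-parabolic subgroup of a finitely generated relatively hyperbolic group. Let $B\curvearrowright I$ be a faithful action on a nonempty set, with all orbits infinite. Let $G\in\WR(A,B\curvearrowright I)$ have property (T).

Then $G$ is ICC. If $H$ is any group and $\theta\colon\Lv(G)^t\to\Lv(H)$ is a $*$-isomorphism, where $t>0$, then $t=1$ and there are an isomorphism $\delta\colon G\to H$, a character $\eta\colon G\to\mathbb T$ and a unitary $w\in\Lv(H)$ such that
$$\theta(u_g)=\eta(g)\,wv_{\delta(g)}w^*\qquad\text{for all } g\in G.$$
Here $u_g$ and $v_h$ are the canonical unitaries of $\Lv(G)$ and $\Lv(H)$.
\end{thm}

The peripheral subgroups need not be residually finite, exact or weakly amenable. Hyperbolic groups are the case of an empty peripheral family. The theorem goes beyond \cite{CIOS1,CIOS2} already for $A=\mathbb Z$, as the next two corollaries show. The first extends \cite[Corollary 1.5]{CIOS1}. In it, $E(g)$ is the maximal virtually cyclic subgroup containing $g$.

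\begin{cor}\label{filling}
Let $\Gamma$ be an ICC group with property (T) that is hyperbolic relative to finitely many proper subgroups. Let $g\in\Gamma$ be loxodromic, with $\langle g^d\rangle\lhd E(g)$. For every sufficiently large multiple $k$ of $d$, the group $\Gamma/[R,R]$ is W$^*$-superrigid, where $R$ is the normal closure of $g^k$.
\end{cor}

\begin{cor}\label{out}
For every countable group $Q$ there are $2^{\aleph_0}$ pairwise non-isomorphic, W$^*$-superrigid, ICC groups $G$ with property (T) such that $\mathrm{Out}(G)\cong\mathrm{Out}(\Lv(G))\cong Q$.
\end{cor}

These groups and their outer automorphism groups come from \cite{CIOS2}. What we add is their superrigidity.

Property (T) cannot be omitted from Theorem \ref{main}, by \cite[Theorem 1.2]{IPV}. Nor can finite orbits be allowed. Indeed, let $G$ be as in the theorem with $A=\mathbb Z/4\mathbb Z$. Then $G\times A$ is a wreath-like product with one extra fixed point, and $\Lv(G\times A)\cong\Lv(G\times(\mathbb Z/2\mathbb Z)^2)$. We have not been able to remove the geometric assumption on $B$, or to weaken it to acylindrical hyperbolicity. Remark \ref{general} isolates what is missing.

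The proof has two parts. The first, Theorem \ref{normal}, replaces the theorem of Popa and Vaes \cite{PV14} on normalizers in crossed products by hyperbolic groups. That theorem was applied to relatively hyperbolic groups with residually finite peripheral subgroups in \cite{CIK}, and commuting subalgebras for exact peripheral subgroups are studied in \cite{CTY,Ch}. We use instead an asymptotic form of the Cotlar identity of Mei and Ricard \cite{MR}. The second part, outlined in Section \ref{super}, works for arbitrary $B$. It replaces the solidity and orbit equivalence arguments of \cite{CIOS1}, which need an abelian base and amenable stabilizers.

\section{Relatively hyperbolic groups and wreath-like products}

\subsection{Intervals in relatively hyperbolic groups}\label{geom}

Let $\Gamma$ be finitely generated and hyperbolic relative to a finite family of infinite subgroups. We use the description by cusp uniform actions \cite{Bo,Hr}. Thus $\Gamma$ acts properly on a proper hyperbolic geodesic space $X$. There is an invariant, locally finite family of disjoint horoballs $\mathcal H_c$, indexed by the parabolic points $c\in\partial X$, and $\Gamma$ acts cocompactly on their complement. The stabilizers $\Gamma_c$ are the conjugates of the peripheral subgroups, and they act cocompactly on the horospheres. We fix a point $o$ outside the horoballs, and we write $x$ for $xo$ when $x\in\Gamma$.

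A subgroup $B<\Gamma$ is \emph{parabolic} if it lies in some $\Gamma_c$. It is \emph{non-elementary} if it is neither parabolic nor virtually cyclic (finite groups count as virtually cyclic). In that case $B$ preserves no probability measure on $X\cup\partial X$, and every infinite normal subgroup of $B$ is non-elementary, hence nonamenable. The group $B$ in Theorem \ref{main} is infinite and has property (T), so it is non-elementary.

Let $V$ be the disjoint union of $\Gamma$ and the set of parabolic points. For $c\in\Gamma$ put $\mathcal H_c=\{co\}$ and $\Gamma_c=\{1\}$. For $c\in V$ put $\ell(c)=d(o,\mathcal H_c)$. Gromov products are denoted by $(\cdot|\cdot)$.

\begin{lem}\label{intervals}
There are a constant $C$ and a $\Gamma$-equivariant family of finite sets $\I(x,y)=\I(y,x)\subset V$, for $x,y\in\Gamma$, with the following properties.
\begin{enumerate}
\item[(a)] For each $c\in V$, the indicator function $\sigma_c$ of $\{(x,y)\mid c\in\I(x,y)\}$ is a bounded Schur multiplier of $\mathbb B(\ell^2\Gamma)$.
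\item[(b)] The sets $m(x_0,x_1,x_2)=\I(x_0,x_1)\cap\I(x_1,x_2)\cap\I(x_0,x_2)$ are nonempty, contain at most one parabolic point, and form finitely many $\Gamma$-orbits.
\item[(c)] Every $c\in\I(1,g)$ satisfies $\ell(c)\le(g|c)_o+C$. For each $n$, at most $C$ elements $c\in\I(1,g)$ satisfy $n\le\ell(c)\le n+1$.
\item[(d)] Let $c\in m(x_0,x_1,x_2)$, $y_0\in\{x_1,x_2\}$ and $y_1\in\{x_0,x_2\}$. If $(y_0|c)_{x_0}\le R$ and $(y_1|c)_{x_1}\le R$, then $d(x_0,x_1)\le4R+C$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $\approx$ for equality up to a uniformly bounded error. For $c\in\Gamma$ let $\beta_c=d(c,\cdot)$. For parabolic $c$ let $\beta_c$ be a Busemann function at $c$ with $\beta_c\approx0$ on the horosphere. Then $\beta_c(x)\approx\ell(x^{-1}c)\ge0$ for $x\in\Gamma$. Put $D_c(x,y)=\frac12(d(x,y)-\beta_c(x)-\beta_c(y))$. Approximation by trees gives
\begin{gather}
D_c(x,y)\approx-\min_{[x,y]}\beta_c,\qquad (y|c)_x\approx\beta_c(x)+D_c(x,y),\label{g1}\\
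D_c(x_0,x_1)\le\max\{D_c(x_0,x_2),D_c(x_1,x_2)\}+O(1),\label{g2}\\
\min_{i<j}D_c(x_i,x_j)\approx-\beta_c(z),\label{g3}
\end{gather}
where $z$ is a center of the triangle $x_0x_1x_2$. We also need the following fact.

$(*)$ For fixed $r$, the sets $\{c\mid\beta_c(z)\le r\}$, $z\in X$, are contained in translates of finitely many finite subsets of $V$.

Indeed, such a set is a singleton when $z$ is deep in a horoball, and $\Gamma$ acts cocompactly on the remaining points $z$.

We define a symmetric $\Gamma_c$-invariant kernel $\sigma_c$ for one $c$ in each orbit, and translate. Let $c$ be parabolic. Choose a $\Gamma_c$-equivariant map $h\colon\Gamma\to\Gamma_c$ such that $h(x)$ is uniformly close to the point where a ray $[x,c)$ meets the horosphere. Then $D_c(x,h(x))\approx0$, so \eqref{g2} gives $\max\{D_c(x,y),0\}\approx\frac12d(h(x),h(y))$. Put $\sigma_c(x,y)=1$ if $d(h(x),h(y))>r_0$, and $\sigma_c(x,y)=0$ otherwise. The kernel $1-\sigma_c$ is a finite sum of indicator functions of relations $h(y)=h(x)s$ with $s\in\Gamma_c$. This gives (a). By \eqref{g3} we can take $r_0$ so large that $c\in m(x_0,x_1,x_2)$ forces $z\in\mathcal H_c$. At most one parabolic point has this property.

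Conversely, if $z$ is deep enough in $\mathcal H_c$, then $c\in m(x_0,x_1,x_2)$. So by cocompactness there is $r_1$ such that every other triangle admits $c\in\Gamma$ with $(x_i|x_j)_c\le r_1$ for all $i<j$. Since $X\cup\partial X$ is compact, we can partition $\Gamma$ into finitely many cells so that distinct elements of a cell have Gromov product at $o$ much larger than $r_1$. Put $\sigma_1(x,y)=1$ if the cells of $x$ and $y$ contain points $x'$ and $y'$ with $(x'|y')_o\le r_1$, and $\sigma_1(x,y)=0$ otherwise. This is a finite sum of product kernels, so (a) holds. It equals $1$ if $(x|y)_o\le r_1$, and by hyperbolicity it vanishes unless $(x|y)_o\le r_1+O(1)$.

Now $m(x_0,x_1,x_2)$ is always nonempty, and $c\in\I(x,y)$ implies $D_c(x,y)\ge-O(1)$. The rest of (b) follows from \eqref{g3} and $(*)$. The first claim of (c) follows from \eqref{g1}. If $c\in\I(1,g)$ and $\ell(c)\approx n$, then $\beta_c\le O(1)$ at the point of $[o,g]$ at distance $\min\{n,d(o,g)\}$ from $o$. So $(*)$ gives the second claim, and the intervals are finite.

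In (d), \eqref{g1} bounds $\beta_c(x_0)$, $\beta_c(x_1)$, $D_c(x_0,y_0)$ and $D_c(x_1,y_1)$ by $R+O(1)$. By \eqref{g2} the same bound holds for $D_c(x_0,x_1)$. The definition of $D_c$ now gives (d).
\end{proof}

\subsection{Wreath-like products}

For $G\in\WR(A,B\curvearrowright I)$ and $J\subset I$, we write $K_J=\bigoplus_{i\in J}A_i$ and $K=K_I$. We use Neumann's lemma: if all orbits are infinite, then for every finite $J\subset I$ there is $b\in B$ with $bJ\cap J=\emptyset$.

\begin{lem}\label{icc}
In the setting of Theorem \ref{main}, every $b\in B\setminus\{1\}$ moves infinitely many points of $I$. Consequently, $G$ is ICC and $\Lv(K)'\cap\Lv(G)$ is the center of $\Lv(K)$.
\end{lem}

\begin{proof}
The elements with finite support form a locally finite normal subgroup of $B$, which must be finite. Its support is a finite invariant set, hence empty. If $g\in G\setminus K$ moves $i$ and $1\ne a\in A_i$, then $[a,g]$ has support $\{i,\pi(g)i\}$. So $g$ has infinitely many $K$-conjugates. If $1\neq g\in K$, then the conjugates of $g$ have infinitely many different supports.
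\end{proof}

\begin{proof}[Proof of Corollaries \ref{filling} and \ref{out}]
By \cite[Theorem 2.6]{CIOS1}, we have $\Gamma/[R,R]\in\WR(\mathbb Z,B\curvearrowright I)$, where $B=\Gamma/R$ is ICC and acts transitively with finite stabilizers. Add to the peripheral structure of $\Gamma$ the subgroups $E(g)$ and $E(g')$, for a loxodromic element $g'$ not commensurable with $g$ \cite{Os06}. By \cite{Os07}, for large $k$ the group $B$ is hyperbolic relative to the images of these peripheral subgroups, and $E(g')$ embeds in $B$. Distinct peripheral subgroups have finite intersections, and $B\ne E(g')$ because $B$ is ICC. So $B$ is infinite and non-parabolic. The action is faithful because $B$ is ICC. Hence Theorem \ref{main} applies.

For Corollary \ref{out}, \cite[Theorem 2.11]{CIOS2} provides $2^{\aleph_0}$ pairwise non-isomorphic perfect groups $G$ with $\mathrm{Out}(G)\cong Q$ that satisfy the assumptions of Theorem \ref{main}. The computation of $\mathrm{Out}(\Lv(G))$ is \cite[Corollary 2.10]{CIOS2}.
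\end{proof}

\section{Preliminaries on von Neumann algebras}

\subsection{Intertwining-by-bimodules and tight sets}

Let $\Q\subset p\M p$ and $\N\subset\M$ be tracial von Neumann algebras. Following Popa \cite{Po06}, we write $\Q\prec\N$ if there are a normal $*$-homomorphism $\psi\colon\Q\to\Mat_k\otimes\N$ and a nonzero partial isometry $W\in\Mat_{1,k}\otimes p\M$ with $xW=W\psi(x)$ for all $x\in\Q$. If a group of unitaries $\mathscr G$ generates $\Q$, then $\Q\nprec\N$ if and only if some sequence $u_n\in\mathscr G$ satisfies $\|E_\N(x^*u_ny)\|_2\to0$ for all $x,y\in p\M$.

We will use two results from the literature.

\begin{thm}[{\cite[Corollary 4.3]{CIOS1}, after \cite{IPV}}]\label{bern}
Let an ICC group $G$ act on a set $I$. Let $G$ also act on a tracial tensor product $P=\overline\bigotimes_IN$, preserving the trace, so that $g$ maps the $i$-th factor onto the $gi$-th. Let $\Q$ be a property (T) subfactor of a corner of $\Mat_k\otimes(P\rtimes G)$. If $\Q\nprec P\rtimes\mathrm{Stab}_G(i)$ for all $i$, then there is $W\in\Mat_k\otimes(P\rtimes G)$ with $W^*W=1_\Q$ and $W\Q W^*\subset\Mat_k\otimes\Lv(G)$.
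\end{thm}

\begin{thm}[{\cite[Lemma 2.4]{PV22}, after \cite{IPV,KV}}]\label{height}
Let $G$ be ICC, and let $\mathscr G$ be a group of unitaries generating $\Lv(G)^t=p(\Mat_n\otimes\Lv(G))p$ whose adjoint action is weakly mixing. Write $v=\sum_gv(g)\otimes u_g$, and assume that $\inf_{v\in\mathscr G}\max_g\|v(g)\|_2>0$. Then $t=1$ and $\mathscr G$ is unitarily conjugate into $\mathbb T\cdot\{u_g\mid g\in G\}$.
\end{thm}

For the rest of this section, $\M=\N\ot\Lv(\Gamma)$ with $(\N,\tau)$ tracial, and $\M_0=\N\otimes_{\rm alg}\mathbb C\Gamma$. We write $x=\sum_gx_g\otimes\lambda_g$, and we let $x^F$ be the part of this sum over a set $F\subset\Gamma$. A norm-bounded subset of $\M$ is \emph{tight} if $\|x-x^F\|_2\to0$ uniformly on it as the finite set $F$ increases to $\Gamma$. Adjoints and products of tight sets are tight, since $\|x^F\|\le|F|\,\|x\|$. A bounded sequence $y_n$ \emph{escapes} if $\|(y_n)_g\|_2\to0$ for every $g$. The following lemma is standard.

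\begin{lem}\label{tight}
Let $\mathscr G\subset\mathscr U(p\M p)$ be a group. There is a largest projection $z\le p$ such that $\mathscr Gz$ is tight, and it commutes with all unitaries normalizing $\mathscr G$. If $z=0$, then $\mathscr G$ contains an escaping sequence. If $z=p$, then the unit ball of $\mathscr G''$ is tight.
\end{lem}

\begin{proof}
The elements $x\in p\M$ with $\mathscr Gx$ tight form a right ideal whose unit ball is $\|\cdot\|_2$-closed. This ideal is therefore $z\M$ for a projection $z$. It is invariant under left multiplication by the normalizer. If $z\neq p$, then $\mathscr G''(p-z)\nprec\N$, since the entries of an intertwiner would lie in the ideal. This proves the claim for $z=0$. Now let $z'$ be the projection associated with $\mathscr U(\mathscr G'')$. If $z'\ne p$, then $\mathscr G''(p-z')\nprec\N$. So $\mathscr G(p-z')$ contains an escaping sequence, and $\mathscr G$ is not tight.
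\end{proof}

\subsection{An asymptotic Cotlar identity}

Let $\Gamma$ be as in Section \ref{geom}. Fix a small $\alpha>0$. Let $\mathfrak A$ be the algebra of functions on $\Gamma o\cup\partial X$ that satisfy $|f(x)-f(y)|\le C_fe^{-\alpha(x|y)_o}$. It is a $\Gamma$-invariant dense $*$-subalgebra of $C(\Gamma o\cup\partial X)$. We let $f\in\mathfrak A$ act on $\Lv^2(\M)$ by multiplying the coefficient $x_g$ by $f(g)$, and we let $\M_0$ act by left multiplication. The products $rf$, with $r\in\M_0$ and $f\in\mathfrak A$, span a $*$-algebra $\A_0$. It is also spanned by the products $fr$.

For every $s\in\Gamma$ we have $f(gs)-f(g)\to0$ as $g\to\infty$. Hence
\begin{equation}\label{right}
\|a(y_nr)-a(y_n)r\|_2\to0\qquad(a\in\A_0,\ r\in\M_0)
\end{equation}
whenever $y_n$ is bounded in $\Lv^2(\M)$ and each of its coefficients tends to $0$.

For $a,a'\in\A_0$ and $y,\xi,\zeta\in\M$, put $y\cdot a'=(a'^*(y^*))^*$ and
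$$\Theta_{a,a'}(y,\xi,\zeta)=\langle y\,a'(\xi),a^*(\zeta)\rangle-\langle a(y)\,a'(\xi),\zeta\rangle-\langle(y\cdot a')\,\xi,a^*(\zeta)\rangle+\langle a(y\cdot a')\,\xi,\zeta\rangle.$$
In each term at least one of the three entries is a bounded operator, so the terms make sense. For free groups and locally constant functions, the next lemma is the Cotlar identity of \cite{MR}. Its proof borrows from Haagerup's inequality \cite{Ha} and from Ozawa's use of inclusion--exclusion in \cite{Oz}.

\begin{lem}\label{cotlar}
If $y_n\in(\M)_1$ escapes, then $\Theta_{a,a'}(y_n,\xi,\zeta)\to0$, uniformly in $\xi,\zeta\in(\M)_1$.
\end{lem}

\begin{proof}
For $a=rf$ and $a'=f'r'$, \eqref{right} gives $\Theta_{a,a'}(y_n,\xi,\zeta)-\Theta_{f,f'}(y_n,r'\xi,r^*\zeta)\to0$ uniformly. So it suffices to prove that, for all $R$ and all $y,\xi,\zeta\in(\M)_1$,
\begin{equation}\label{est}
|\Theta_{f,f'}(y,\xi,\zeta)|\le Ce^{-\alpha R/2}+C_R\sum_{d(o,g)\le4R+C}\|y_g\|_2 .
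\end{equation}
Here the constants depend on $f$ and $f'$. By Kaplansky's density theorem we may assume that $y,\xi,\zeta\in\M_0$. Then
$$\Theta_{f,f'}(y,\xi,\zeta)=\sum_{g,k\in\Gamma}\big(f(gk)-f(g)\big)\big(f'(k)-f'(g^{-1})\big)\,\tau(y_g\xi_k\zeta_{gk}^*).$$
We view this as a sum over $(x_0,x_1,x_2)\in\Gamma\backslash\Gamma^3$, with $g=x_0^{-1}x_1$ and $k=x_1^{-1}x_2$. Insert the identity $1=\sum(-1)^{|S|+1}$, where $S$ runs through the nonempty subsets of $m(x_0,x_1,x_2)$. By Lemma \ref{intervals}(b), only finitely many orbits of sets $S$ occur. Each such $S$ contains a point $c$ for which $\Gamma_c$ has finite index in the stabilizer of $S$: take $c\in S\cap\Gamma$ if this set is nonempty, and otherwise $S=\{c\}$.

Fix $S$ and $c$, and put $\sigma=\prod_{s\in S}\sigma_s$. Consider the matrix $\mathbf y=(\sigma(x,x')y_{x^{-1}x'})_{x,x'\in\Gamma}$, and define $\boldsymbol\xi$ and $\boldsymbol\zeta$ in the same way. By Lemma \ref{intervals}(a), they have norm at most $C$. They belong to $\N\ot\lambda(\Gamma_c)'$, which carries the trace $\Tr(T)=\sum_{x\in\Gamma_c\backslash\Gamma}\tau(T_{xx})$. Put
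$$\phi(x,x')=f(x^{-1}x')-f(x^{-1}c),$$
and define $\phi'$ from $f'$ likewise. The two differences in the formula for $\Theta_{f,f'}$ are $\phi(x_0,x_2)-\phi(x_0,x_1)$ and $\phi'(x_1,x_2)-\phi'(x_1,x_0)$. So $\Theta_{f,f'}$ is a fixed finite linear combination of sums
\begin{equation}\label{term}
\sum_{\Gamma_c\backslash\Gamma^3}\phi(x_0,x_i)\,\phi'(x_1,x_j)\,\tau\big(\mathbf y_{x_0x_1}\,\boldsymbol\xi_{x_1x_2}\,(\boldsymbol\zeta_{x_0x_2})^*\big),
\end{equation}
with $i\in\{1,2\}$ and $j\in\{0,2\}$.

Let $\omega(x)=e^{-\alpha\ell(x^{-1}c)/2}$. The map $\Gamma_cx\mapsto x^{-1}c$ is injective, so Lemma \ref{intervals}(c) gives
$$\|\omega\mathbf y\|_{2,\Tr}^2\le\sum_g\|y_g\|_2^2\sum_{c'\in\I(1,g)}e^{-\alpha\ell(c')}\le C.$$
The same bound holds for $\mathbf y\omega$, $\omega\boldsymbol\xi$ and $\omega\boldsymbol\zeta$. On the support of $\sigma$ we can write $\phi(x,x')=\omega(x)\psi(x,x')$ with $|\psi(x,x')|\le Ce^{-\alpha(x'|c)_x/2}$, again by Lemma \ref{intervals}(c). We define $\psi'$ likewise.

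In \eqref{term}, each of $\psi(x_0,x_i)$ and $\psi'(x_1,x_j)$ multiplies the entries of one matrix. So one of the three matrices is left unchanged. The weights $\omega(x_0)$ and $\omega(x_1)$ can be attached to the other two, one to each, which makes them square integrable. H\"older's inequality for $\Tr$ then bounds \eqref{term} by $C\|\psi\|_\infty\|\psi'\|_\infty$. This remains true if $\psi$ and $\psi'$ are replaced by other bounded invariant kernels.

Hence we may discard the triples with $(x_i|c)_{x_0}>R$ or $(x_j|c)_{x_1}>R$, at a cost of $Ce^{-\alpha R/2}$. By Lemma \ref{intervals}(d), what remains has the form
$$\sum_{d(o,g)\le4R+C}\tau\Big(y_g\sum_k\gamma(g,k)\,\xi_k\zeta_{gk}^*\Big),\qquad|\gamma(g,k)|\le C\,|\I(1,g)|.$$
Since $\sum_k\xi_k\xi_k^*\le1$ and $\sum_k\zeta_k\zeta_k^*\le1$, the inner sum has operator norm at most $C|\I(1,g)|$. This proves \eqref{est}.
\end{proof}

\subsection{An intertwining result for normal subgroups}

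Fix a non-elementary subgroup $B<\Gamma$. We call $\Q\subset p\M p$ \emph{large} if the following holds for every von Neumann algebra $\B\supset\M$: if $p\B p$ has a $\Q$-central normal state, then $\N'\cap\B$ has an $\Ad\lambda(B)$-invariant state. The use of states on boundary crossed products below follows \cite{BC,BIP}.

\begin{thm}\label{normal}
Let $w\colon\Lambda\to\mathscr U(p\M p)$ be a homomorphism such that $w(\Lambda)''$ is large, and let $\Lambda_0\lhd\Lambda$. Assume that either $\Lambda_0$ is amenable, or $\Lambda$ is a wreath-like product with infinite orbits and $\Lambda_0=K$. Then $w(\Lambda_0)$ is tight.
\end{thm}

\begin{proof}
Suppose not. Cutting down by the complement of the projection of Lemma \ref{tight}, we may assume that this projection is $0$ for $w(\Lambda_0)$. Then there is an escaping sequence $y_n\in w(\Lambda_0)$.

Let $\A$ be the norm closure of $\A_0$. For $\xi\in\mathscr U(p\M p)$, define $\omega_\xi(a)=\langle a(\xi),\xi\rangle$ for $a\in\A$. Let $\mathcal K$ be the weak$^*$ closed convex hull of these functionals. All of them restrict to $\tau(p\,\cdot)$ on $\M_0$. Let $e\in C^*(\M_0)^{**}\subset\A^{**}$ be the central support of $\tau$, and put $\B=e\A^{**}e$. Then $\M=C^*(\M_0)^{**}e\subset\B$, and $\mathcal K$ consists of normal functionals on $p\B p$.

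For $u\in\mathscr U(p\M p)$ put ${}^u\psi=\psi(u^*\cdot u)$. If $r\in(\M_0)_1$, then $\|{}^u\psi-{}^r\psi\|\le2\|u-r\|_2$ on $\mathcal K$. It follows that $\psi\mapsto{}^u\psi$ is weak$^*$ continuous on $\mathcal K$ and sends $\omega_\xi$ to $\omega_{u\xi}$.

\smallskip
{\it Step 1. Some $\psi\in\mathcal K$ is fixed by $w(\Lambda_0)$.}

This is clear if $\Lambda_0$ is amenable. In the other case, for finite $J\subset I$ let $z_J$ be the projection that Lemma \ref{tight} associates with $w(K_{I\setminus J})$. These projections increase with $J$, commute with $w(K)$, and satisfy $w_gz_Jw_g^*=z_{gJ}$. Choose $g$ with $gJ\cap J=\emptyset$. Then $K=K_{I\setminus J}K_{I\setminus gJ}$, so $w(K)(z_J\wedge z_{gJ})$ is tight, and $z_J\wedge z_{gJ}=0$. Hence $2\tau(z_J)\le\tau(z_{J\cup gJ})$. Taking the supremum over $J$ shows that every $z_J$ is $0$.

We can therefore find an escaping sequence $y_n'\in w(K)$ that eventually commutes with each $w_k$, $k\in K$. Let $\psi$ be a weak$^*$ limit of $\omega_{y_n'}$ along an ultrafilter. By \eqref{right} and approximation of $w_k$ in $\|\cdot\|_2$, we have ${}^{w_k}\psi=\lim\omega_{y_n'w_k}=\psi$.

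\smallskip
{\it Step 2. Let $\varphi^+$ and $\varphi^-$ be the limits of $\omega_{y_n}$ and $\omega_{y_n^*}$ along a free ultrafilter. If $\psi\in\mathcal K$ is fixed by $w(\Lambda_0)$, and $a\in\A_0$ satisfies $0\le a\le1$, then}
\begin{equation}\label{nocancel}
|\psi(a)-\varphi^+(a)|\le2\psi(1-a)^{1/2}+2\varphi^-(a)^{1/2}.
\end{equation}

Let $y,\xi\in\mathscr U(p\M p)$, and consider $\Theta_{a,a}(y,\xi,y\xi)$. If we replace $a(\xi)$ by $\xi$ in its first two terms, their difference becomes $\omega_{y\xi}(a)-\omega_y(a)$. The error is at most $2\|(1-a)\xi\|_2$. The last two terms are each bounded by $\|a(y^*)\|_2$. So Lemma \ref{cotlar} gives
$$|\omega_{y_n\xi}(a)-\omega_{y_n}(a)|\le2\omega_\xi(1-a)^{1/2}+2\omega_{y_n^*}(a)^{1/2}+\e_n,$$
where $\e_n\to0$ does not depend on $\xi$. By concavity and continuity, this inequality holds with any element of $\mathcal K$ in place of $\omega_\xi$. As ${}^{y_n}\psi=\psi$, we obtain \eqref{nocancel}.

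\smallskip
{\it Step 3. Conclusion.}

The map $f\mapsto efe$ sends $\mathfrak A$ into $\N'\cap\B$, and it is positive and $\Gamma$-equivariant. Since $B$ preserves no probability measure on $X\cup\partial X$, largeness implies that $p\B p$ has no $w(\Lambda)$-central normal state. Hence the adjoint representation of $\Lambda$ on $p\Lv^2(\B)p$ has no nonzero invariant vector.

Let $\eta$ and $\eta'$ be the vectors of the positive cone that represent $\psi$ and $\varphi=\varphi^++\varphi^-$. The numbers $\langle w_g\eta w_g^*,\eta'\rangle$ are nonnegative, and $0$ lies in their closed convex hull. So, given $\e>0$, one of them is less than $\e$. For this $g$ put $\psi'={}^{w_g}\psi$. The Powers--St{\o}rmer inequality gives $\|\psi'-\varphi\|>\psi'(1)+\varphi(1)-2\e$. Thus there is $a\in\A_0$ with $0\le a\le1$ and $\psi'(1-a)+\varphi(a)<\e$.

Since $\Lambda_0$ is normal, $\psi'$ is fixed by $w(\Lambda_0)$. Applying \eqref{nocancel} to $\psi'$ gives $\tau(p)-\e\le4\sqrt\e$. This is false for small $\e$.
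\end{proof}

\section{W$^*$-superrigid groups with property (T)}\label{super}

We first describe the strategy. Suppose that $\Lv(H)=\Lv(G)^t$. Each $v_h$ has a Fourier distribution $\mu_h$ on $B$. The main task is to show that these distributions have atoms of uniformly positive size.

Theorem \ref{normal}, applied to the comultiplication of $H$, shows that $\Lv(K)$ is almost supported on subsets of $H$ on which the $\mu_h$ are tight. From this we construct a measure space with commuting actions of $H$ and $B$, inside the basic construction for $\Lv(K)$.

Next we use Popa's malleability argument \cite{Po06,Po07}. The Bernoulli deformation of $\Lv(K)$ cannot extend to $\Lv(G)$, which has property (T). But the obstruction does not affect the spectral measures of vectors over our measure space, and we apply property (T) to these measures. This produces the atoms. Theorems \ref{bern} and \ref{height} then finish the proof.

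\subsection{Bounded subsets of $H$}

Let $G$ and $H$ be as in Theorem \ref{main}. Put $M=\Lv(G)$ and $P=\Lv(K)$. Fix $n\ge t$, and put $\widetilde M=\Mat_n\otimes M$ and $\widetilde P=\Mat_n\otimes P$. Since $P$ is diffuse, we can identify $\Lv(H)=p\widetilde Mp$ for a projection $p\in\widetilde P$. Put $P_0=p\widetilde Pp$. The group $H$ is ICC, and it has property (T) by \cite{CJ}. Let $\Delta(v_h)=v_h\otimes v_h$ be the comultiplication of $\Lv(H)$.

Choose lifts $\widehat b\in G$ of the elements $b\in B$, with $\widehat1=1$. Every $x\in\widetilde M$ decomposes as $\sum_bx_b$ with $x_b\in\widetilde Pu_{\widehat b}$. Put $\mu_h(b)=\|(v_h)_b\|_2^2$, using the normalized trace of $\Lv(H)$. We call $S\subset H$ \emph{bounded} if the family of probability measures $(\mu_h)_{h\in S}$ is tight. Equivalently, $\{\varrho(v_h)\mid h\in S\}$ is tight, where
$$\varrho\colon\widetilde M\to\widetilde M\ot\Lv(\Gamma),\qquad\varrho(x)=\sum_bx_b\otimes\lambda_b.$$
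Finite sets are bounded, and so are products and inverses of bounded sets.

\begin{prop}\label{bounded}
\begin{enumerate}
\item[(i)] Every amenable normal subgroup of $H$ is bounded.
\item[(ii)] For every $\e>0$ there is a bounded set $S\subset H$ such that $\sum_{h\notin S}|\tau(xv_h^*)|^2\le\e$ for all $x\in(P_0)_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Largeness of a finite factor $\Q$ is equivalent to largeness of any nonzero corner $q\Q q$. Indeed, a $q\Q q$-central functional $\varphi$ extends to the $\Q$-central functional $\sum_j\varphi(s_j^*\cdot s_j)$, where $s_j\in\Q q$ are finitely many elements with $\sum_js_js_j^*=1$. The factor $\varrho(\widetilde M)$ is large, because $\Ad\varrho(u_g)=\Ad\lambda_{\pi(g)}$ on the commutant of $\widetilde M\otimes1$. So $\varrho(\Lv(H))$ is large, and Theorem \ref{normal} gives (i).

For (ii), realize $\widetilde M$ as a corner of $\Mat_m\otimes\Lv(H)$ in such a way that $p$ corresponds to $e_{11}\otimes1$. Consider
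$$\Phi=(\id\otimes\id\otimes\varrho)(\id\otimes\Delta)\colon\Mat_m\otimes\Lv(H)\to\big(\Mat_m\otimes\Lv(H)\ot\widetilde M\big)\ot\Lv(\Gamma).$$
On the commutant of the first two tensor factors, $\Ad\Phi(1\otimes v_h)=\Ad\varrho(v_h)$. So the image of $\Phi$ is large, and hence so is its corner $\Phi(e_{11}\otimes M)$. By Theorem \ref{normal} and Lemma \ref{tight}, the image of $e_{11}\otimes(P)_1$ is tight. Therefore so are the images of $(\widetilde P)_1$ and $(P_0)_1$.

This means that there are finite sets $F_j\subset B$ with
$$\sum_h|\tau(xv_h^*)|^2\,\mu_h(B\setminus F_j)\le4^{-j}\e\qquad\text{for all }x\in(P_0)_1,\ j\ge1.$$
Take $S=\{h\mid\mu_h(B\setminus F_j)\le2^{-j}\text{ for all }j\}$.
\end{proof}

\subsection{An invariant abelian subalgebra}

Consider the $\Lv(H)$-$M$-bimodule $\mathcal L=p(\mathbb C^n\otimes\Lv^2(M))$, and let $\C$ be the commutant of the right action of $P$. The group $H$ acts on $\C$ by $\alpha_h=\Ad v_h$. The group $B$ acts by $\rho_b$, which is conjugation by the unitary $\xi\mapsto\xi u_{\widehat b}^*$. These actions commute, as in a von Neumann coupling \cite{IPR}. The fixed point algebra of $\rho$ is $\Lv(H)$. By Lemma \ref{icc}, the fixed point algebra of $\alpha$ is the center of $\C$. The joint action is ergodic.

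Let $e_b\in\C$ be the projection onto $p(\mathbb C^n\otimes\Lv^2(P)u_{\widehat b}^*)$, and put $e_F=\sum_{b\in F}e_b$. Then $\rho_b(e_c)=e_{bc}$. The canonical trace $\Tr$ of $\C$ is invariant under both actions, and we normalize it by $\Tr(e_1)=1$. We have
$$\Tr(xe_b)=\tau(x)\ \text{ for }x\in\Lv(H),\qquad\|e_bv_he_c\|_2^2=\mu_h(b^{-1}c).$$
The operator valued weight $\mathbb E=\sum_b\rho_b$ satisfies $\tau\circ\mathbb E=\Tr$.

\begin{prop}\label{abelian}
There is an abelian von Neumann subalgebra $\mathcal Z\subset\C$ that is invariant under $H\times B$ and on which $\Tr$ is semifinite.
\end{prop}

\begin{proof}
Call $T\in\C\cap\Lv^2(\C)$ \emph{compact} if $\{\alpha_h(T)\mid h\in S\}$ is precompact in $\Lv^2(\C)$ for every bounded set $S$. The compact elements form an $H\times B$-invariant $*$-algebra. Let $\C_0$ be its weak closure.

\smallskip
{\it Step 1. There is a nonzero compact element $a\ge0$ with $\mathbb E(a)\le1$.}

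Let $\zeta$ be the element of least $2$-norm in the closed convex hull of
$$\{\Delta(u)(1\otimes e_1)\Delta(u)^*\mid u\in\mathscr U(P_0)\}\subset\Lv(H)\ot\C.$$
By Proposition \ref{bounded}(ii), for some finite $F$ all these elements have inner product at least $1/2$ with $1\otimes e_F$. So $\zeta\ne0$. Moreover, $0\le\zeta\le1$, and $\zeta$ commutes with $\Delta(P_0)$. The inequality $(\tau\otimes\Tr)(\Delta(x)\zeta\Delta(x)^*)\le\|x\|_2^2$ passes to the closed convex hull. Since $\zeta^2\le\zeta$, it gives $\|\Delta(x)\zeta\|_2\le\|x\|_2$ for $x\in\Lv(H)$. Put $a=(\tau\otimes\id)(\zeta)$. Then $a\ne0$, and $\mathbb E(a)\le1$ by the same convexity argument.

Let $S$ be bounded and $\e>0$. There are $y_1,\dots,y_k\in\Lv(H)$ such that every $v_h$, $h\in S$, is within $\e$ of $\sum_jy_j(P_0)_1$ in $\|\cdot\|_2$. To see this, choose partial isometries $s_j\in\widetilde Pp$ such that $\sum_js_js_j^*$ is the central support of $p$ in $\widetilde P$. Then write
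$$(v_h)_b=\sum_j(pu_{\widehat b}s_j)\big(s_j^*u_{\widehat b}^*(v_h)_b\big),$$
and truncate the sums over $b$ and $j$. It follows that $\Delta(v_h)\zeta$ is within $\e$ of $\sum_j\Delta(y_j)\zeta\,\Delta((P_0)_1)$.

For a finite dimensional subspace $E\subset\Lv^2(\C)$, let $\mathcal K_E$ be the space of vectors $\sum_{l\in H}v_l\otimes T_lv_l$ with all $T_l\in E$. These spaces are right $\Delta(\Lv(H))$-modules, and their union is dense. So we can choose $E$ such that every $\Delta(v_h)\zeta$, $h\in S$, is within $2\e$ of $\mathcal K_E$. The coefficient $T_h$ of this vector is $\alpha_h(a)$. Hence $\alpha_h(a)$ is within $2\e$ of $E$, and $a$ is compact.

By ergodicity, it follows that $1\in\C_0$.

\smallskip
{\it Step 2. Let $\Omega$ be the set of $l\in H$ such that $\{hlh^{-1}\mid h\in S\}$ is finite for every bounded $S$. Then $\Omega$ is a bounded normal subgroup of $H$.}

It is clearly a normal subgroup. By Proposition \ref{bounded}(i), it suffices to show that each finitely generated $\Omega_0<\Omega$ is amenable. We use centralizers as in \cite[Theorem 4.1]{DHI}. Every bounded set is covered by finitely many left cosets of the centralizer $\Sigma$ of $\Omega_0$ in $H$. So Proposition \ref{bounded}(ii) gives $P_0\prec\Lv(\Sigma)$. Passing to relative commutants \cite[Lemma 3.5]{Va}, we get $\Lv(\Omega_0)\prec P_0'\cap\Lv(H)$. The latter algebra is abelian by Lemma \ref{icc}. Thus $\Lv(\Omega_0)$ has an amenable direct summand, and $\Omega_0$ is amenable.

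\smallskip
{\it Step 3. We have $\C_0\cap\Lv(H)\subset\Lv(\Omega)$.}

Let $x\in\C_0\cap\Lv(H)$. Choose compact elements $T_j$ with $\|T_j\|\le\|x\|$ and $T_j\to x$ strongly. Then
$$\|\alpha_h(T_j-x)e_1\|_2\le\|(T_j-x)e_F\|_2+2\|x\|\,\|(1-e_F)v_h^*e_1\|_2.$$
So $\alpha_h(T_j)e_1\to\alpha_h(x)e_1$ uniformly for $h$ in a bounded set $S$. Hence $\{v_hxv_h^*\mid h\in S\}$ is precompact in $\ell^2H$. This forces the Fourier support of $x$ to lie in $\Omega$.

\smallskip
{\it Step 4. The center $\mathcal Z$ of $\C_1=\C_0\cap\Lv(\Omega)'$ has the required properties.}

The algebra $\C_1$ is $H\times B$-invariant. By Step 3, its $\rho$-fixed elements are central in $\C_1$. For such an element $x$ and a trace class $T\in\C_1$, we have $\tau(x\mathbb E(T))=\Tr(xT)$. Therefore $\mathbb E(TT')=\mathbb E(T'T)$ for square integrable $T,T'\in\C_1$.

Let $a_1\in\C_1$ be the element of least $2$-norm in the closed convex hull of $\alpha_\Omega(a)$. Since $\Omega$ is bounded, there is a finite $F$ with $\Tr(e_F\alpha_l(a))\ge\Tr(a)/2$ for all $l\in\Omega$. So $a_1\ne0$, and $\mathbb E(a_1)\le1$. A spectral projection of $a_1$ gives a nonzero projection $q\in\C_1$ with $\mathbb E(q)\le C$ for some constant $C$.

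Write the central support of $q$ in $\C_1$ as $z=\sum_js_js_j^*$, with partial isometries $s_j\in\C_1q$. The matrix $(s_is_j^*)_{i,j\le k}$ is positive, so
$$(s_is_j^*)_{i,j}\le\big(\mathbb E(s_is_j^*)\big)_{i,j}=\mathrm{diag}\big(\mathbb E(s_j^*s_j)\big)\le C.$$
Its norm equals that of $\sum_{j\le k}s_j^*s_j$. Hence $\sum_js_j^*s_j\le Cq$, and $\Tr(z)\le C\Tr(q)<\infty$. By ergodicity, $\Tr$ is semifinite on $\mathcal Z$.
\end{proof}

\subsection{A deformation argument for spectral measures}

\begin{prop}\label{atoms}
We have $\inf_{h\in H}\max_{b\in B}\mu_h(b)>0$.
\end{prop}

\begin{proof}
Write $(\mathcal Z,\Tr)=\Lv^\infty(\Xi,m)$. Then $H\times B$ acts ergodically on the standard measure space $\Xi$, preserving $m$. The $B$-translates of the integrable function $E_{\mathcal Z}(e_1)$ sum to $1$. So the $B$-action has finite stabilizers and a measurable transversal of finite measure. By ergodicity, there are a finite subgroup $B_0<B$ and a $B$-equivariant map $\kappa\colon\Xi\to B/B_0$ that is bijective on each $B$-orbit. The set $Y=\kappa^{-1}(B_0)$ is a transversal of finite measure.

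Fix a proper $B$-invariant metric $d$ on $B/B_0$. For $h\in H$ and $\beta\in B/B_0$, put
$$d_h(\xi,\xi')=d(\kappa(h\xi),\kappa(h\xi')),\qquad f_{h,\beta}=\mathbf 1_{\{\xi\mid\kappa(h\xi)=\beta\}}.$$
Each $d_h$ is invariant under the diagonal action of $B$.

Finitely many copies of $\mathcal L$ contain $\Lv^2(M)$ as a right $M$-module. Hence $\mathcal L\cong\Lv^2(P)\otimes\ell^2$ as a right $P$-module, and we identify $\C=P\ot\mathbb B(\ell^2)$. For $\gamma=(h,b)$ there is then a unitary $U_\gamma\in\C$ with
$$\alpha_h\rho_b=\Ad U_\gamma\circ(\Ad u_{\widehat b}\otimes\id),$$
and we take $U_{(h,1)}=v_h$.

We use a variant of the deformations in \cite{Po06,Io}. Put $\D_0=\Lv^\infty([0,1]^I)\ot P\ot P$. Let $\sigma_g$ permute the coordinates of $[0,1]^I$ by $\pi(g)$ and act by $\Ad u_g$ on both copies of $P$. For $s\in[0,1]$ define $\iota_s\colon P\to\D_0$ as follows. At the point $(r_i)\in[0,1]^I$, it sends $\Lv(A_i)$ to the second copy of $P$ if $r_i<s$, and to the first copy otherwise. These embeddings are $G$-equivariant, and $\D_0$ is the tensor product of $\iota_s(P)$ and a complementary subalgebra. For $k,k'\in K$ we have
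$$\langle\iota_s(u_k),\iota_{s'}(u_{k'})\rangle=\delta_{k,k'}(1-|s-s'|)^{|\mathrm{supp}\,k|}.$$
Extend $\sigma_g$ and $\iota_s$ by the identity of $\mathbb B(\ell^2)$, and put $\D=\D_0\ot\mathbb B(\ell^2)$. For $T\in\C\cap\Lv^2(\C)$, we have $\|\iota_s(T)-\iota_{s'}(T)\|_2\to0$ as $|s-s'|\to0$.

Fix $s$ and $s'$. Each $\zeta\in\Lv^2(\D)$ has a spectral measure $\eta_\zeta$ on $\Xi\times\Xi$, given by
$$\eta_\zeta(E\times E')=\|\iota_s(\mathbf 1_E)\,\zeta\,\iota_{s'}(\mathbf 1_{E'})\|_2^2.$$
The map $\zeta\mapsto\eta_\zeta$ is uniformly continuous on bounded sets, for the total variation norm. The unitaries $W_\gamma\zeta=\iota_s(U_\gamma)\sigma_{\widehat b}(\zeta)\iota_{s'}(U_\gamma)^*$ satisfy $\eta_{W_\gamma\zeta}=(\gamma\times\gamma)_*\eta_\zeta$. They need not form a representation. We call $\zeta$ \emph{$(s,s')$-local} if
$$\lim_{R\to\infty}\ \sup_{h\in H}\ \eta_\zeta(\{d_h>R\})=0.$$
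Equivalently, $\Pi_{h,R}\zeta\to\zeta$ uniformly in $h$, where
$$\Pi_{h,R}\zeta=\sum_{d(\beta,\beta')\le R}\iota_s(f_{h,\beta})\,\zeta\,\iota_{s'}(f_{h,\beta'}).$$

\smallskip
{\it Step 1. If $|s-s'|$ is small enough, then there is a nonzero $(s,s')$-local vector.}

For $E\subset\Xi$ of finite measure, let $\bar\eta(E)$ be the restriction of $\eta_{\iota_s(\mathbf 1_E)}$ to the $\sigma$-algebra of $B$-invariant subsets of $\Xi\times\Xi$. This measure has mass $m(E)$ and is countably additive in $E$. For $\gamma=(h,b)$ we have
$$\|W_\gamma\iota_s(\mathbf 1_E)-\iota_s(\mathbf 1_{\gamma E})\|_2=\|\iota_s(\mathbf 1_{\gamma E}U_\gamma)\,\iota_{s'}(U_\gamma)^*-\iota_s(\mathbf 1_{\gamma E})\|_2\to0$$
as $|s-s'|\to0$. Hence $\|h_*\bar\eta(E)-\bar\eta(\gamma E)\|\to0$.

Both $Y$ and $hY$ are transversals. So there are $\gamma_j=(h,b_j)$ and a countable partition $Y=\bigsqcup_jE_j$ such that $Y=\bigsqcup_j\gamma_jE_j$. Summing over $j$ gives $\|h_*\bar\eta(Y)-\bar\eta(Y)\|\to0$ for each $h\in H$.

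Consider the Koopman representation of $H$ for a quasi-invariant measure that dominates $\bar\eta(Y)$. The square root of the density of $\bar\eta(Y)$ is almost invariant. By property (T), if $|s-s'|$ is small, then there is a finite $H$-invariant measure $\nu$ on this $\sigma$-algebra that is not singular to $\bar\eta(Y)$. Choose a $B$-invariant set $O$ on which $\bar\eta(Y)$ is nonzero and at most $C\nu$. Let $\zeta$ be the image of $\iota_s(\mathbf 1_Y)$ under the spectral projection of $O$. Then $\zeta\ne0$ and
$$\eta_\zeta(\{d_h>R\})\le C\nu(\{d_h>R\})=C\nu(\{d_1>R\})\to0.$$

\smallskip
{\it Step 2. For such $s$ and $s'$, the left supports of the local vectors have supremum $1$.}

Let $z\ne0$ be this supremum. Locality is preserved by every $W_\gamma$, and by left multiplication with unitaries in $\iota_s(\C)'\cap\D$. So $z$ commutes with these unitaries and with all $\iota_s(v_h)$. The fixed point algebra of $\alpha$ is the center of $\C$, so $z$ lies in the center of $\D$. Invariance under $W_{(1,b)}$ now gives $\sigma_{\widehat b}(z)=z$ for all $b$. The algebra $\D_0$ is a tensor product over $I$ whose factors are permuted by the $\sigma_{\widehat b}$. Neumann's lemma therefore gives $\tau(z)=\tau(z)^2$, and $z=1$.

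\smallskip
{\it Step 3. There is a nonzero $(0,1)$-local vector.}

Balls of radius $R$ in $B/B_0$ have bounded size. Hence $\|\Pi_{h,R}x\|\le C_R\|x\|$ for $x\in\D$, with $C_R$ independent of $h$. By the triangle inequality for $d$, it follows that the product of a bounded $(s,s')$-local element and a bounded $(s',s'')$-local element is $(s,s'')$-local.

Next, if $\zeta$ is local, then so is the bounded element $\chi(\zeta)=\zeta(1+\zeta^*\zeta)^{-1}$, which has the same left support. Indeed, given $\e>0$, choose a bounded $\zeta'$ within $\e$ of $\zeta$. For large $R$, all the elements $x_h=\Pi_{h,R}\zeta'$ are within $2\e$ of $\zeta$, and they are uniformly bounded. The map $\chi$ is $1$-Lipschitz on $\Lv^2(\D)$. So there is a polynomial $Q$, independent of $h$, such that $\chi(\zeta)$ is within $3\e$ of $x_hQ(x_h^*x_h)$. The last element is fixed by $\Pi_{h,R'}$, where $R'=(2\deg Q+1)R$.

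Take $k$ large. By Step 2, we can successively choose bounded $(\frac{j-1}k,\frac jk)$-local elements $x_j$ with $x_1\cdots x_j\ne0$. The product $x_1\cdots x_k$ is $(0,1)$-local.

\smallskip
{\it Step 4. Conclusion.}

Let $x\ne0$ be $(0,1)$-local. The left action of $\iota_0(\C)$ and the right action of $\iota_1(\C)$ use different tensor factors of $\Lv^2(\D)$. So $\eta_x$ is absolutely continuous with respect to $m\times m$. Choose $R$ such that $\eta_x(\{d_h\le R\})\ge\|x\|_2^2/2$ for all $h$. By absolute continuity, there are a set $E$ of finite measure and $c>0$ such that
$$(m\times m)\big((E\times E)\cap\{d_h\le R\}\big)\ge c\qquad\text{for all }h.$$
Consequently, there is $c'>0$ such that each $h$ admits $b\in B$ with
$$\|\rho_b(\mathbf 1_Y)\,v_h\,\mathbf 1_E\|_2^2=\Tr(\mathbf 1_Ef_{h,bB_0})\ge c'.$$
Choose a finite $F\subset B$ such that $(1-e_F)\mathbf 1_Y$ and $(1-e_F)\mathbf 1_E$ have small $2$-norm. Then $\|e_{bF}v_he_F\|_2^2\ge c'/2$. Hence $\mu_h$ has an atom of size at least $c'/(2|F|^2)$.
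\end{proof}

\subsection{Proof of Theorem \ref{main}}

The group $G$ is ICC by Lemma \ref{icc}. Let $\mathcal R\subset M\ot M$ be the von Neumann algebra of the subgroup $\{(g,g')\mid\pi(g)=\pi(g')\}$. Then $\mathcal R=P\rtimes G$, where $P$ is embedded as $P\otimes1$ and $G$ is embedded diagonally. The action of $G$ on $P$ is by conjugation. This is an untwisted crossed product of the kind considered in Theorem \ref{bern}.

The conditional expectation onto $\Mat_n\otimes\Mat_n\otimes\mathcal R$ sends $v_h\otimes v_h$ to $\sum_b(v_h)_b\otimes(v_h)_b$. By Proposition \ref{atoms}, the $2$-norm of this element is bounded below. So $\Delta(\Lv(H))\prec\mathcal R$.

Let $G_i=\mathrm{Stab}_G(i)$, which has infinite index in $G$. By \cite[Lemma 4.10(b)]{CIOS1}, whose proof only uses that $G$ is ICC, we have $\Delta(\Lv(H))\nprec M\ot\Lv(G_i)$. This algebra contains $P\rtimes G_i$. By \cite[Remark 3.8]{Va}, we can therefore choose the homomorphism $\psi\colon\Lv(H)\to\Mat_k\otimes\mathcal R$ implementing $\Delta(\Lv(H))\prec\mathcal R$ so that $\psi(\Lv(H))\nprec P\rtimes G_i$ inside $\mathcal R$ for all $i$. Theorem \ref{bern} conjugates $\psi(\Lv(H))$ into a matrix algebra over the diagonal copy of $\Lv(G)$. Hence
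$$\Delta(\Lv(H))\prec\{u_g\otimes u_g\mid g\in G\}''.$$

Write $v_h=\sum_gv_h(g)\otimes u_g$, and let $\nu_h$ be the probability measure on $G$ proportional to $\|v_h(g)\|_2^2$. By Popa's criterion, there are a finite set $F\subset G$ and $c>0$ such that
$$\sum_{g\in G}\ \sum_{x,y\in F}\nu_h(g)\,\nu_h(xgy)\ge c\qquad\text{for all }h\in H.$$
So $\max_g\nu_h(g)\ge c/|F|^2$ for all $h$.

Since $H$ is ICC, its adjoint action on $\Lv(H)$ is weakly mixing. Theorem \ref{height} gives $t=1$ and a unitary that conjugates each $v_h$ to a scalar multiple of some $u_{\delta'(h)}$. The map $\delta'\colon H\to G$ is a homomorphism, and the scalars form a character of $H$. The map $\delta'$ is injective because the $v_h$ are orthogonal, and it is surjective because they generate $\Lv(G)$. Take $\delta=\delta'^{-1}$. \qed

\begin{rem}\label{general}
Relative hyperbolicity was used only in Lemma \ref{icc} and Proposition \ref{bounded}. Let $B$ be any group acting on $I\ne\emptyset$ with infinite orbits, so that each nontrivial element moves infinitely many points. Let $G\in\WR(A,B\curvearrowright I)$ have property (T), with $A\neq\{1\}$. Then the conclusion of Theorem \ref{main} holds for every isomorphism $\Lv(G)^t\cong\Lv(H)$ that satisfies (i) and (ii) of Proposition \ref{bounded}. We do not know whether these two conditions always hold, even for regular actions.

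Lemma \ref{icc} and Proposition \ref{bounded} remain valid if $B$ is a subgroup of a finite product of finitely generated relatively hyperbolic groups and all its projections are non-elementary. Indeed, local finiteness passes to the projections, and tightness can be checked one coordinate at a time. So Theorem \ref{main} holds for such $B$ as well.
\end{rem}

\end{document}
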